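\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\T}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ra}{\mathfrak a}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Exc}{Exc}

\begin{document}
\title[Epsilon-regularity at the crack front]{Epsilon-regularity at the crack front\\ for Griffith minimizers in dimension three}
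\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider minimizers of the Griffith energy for a three-dimensional isotropic material with Poisson ratio in $[0,1/3)$. Suppose that a minimizer is close, in some ball, to the opening-mode field of a half-plane crack. We prove that, in a smaller ball, its crack is a $C^{1,\gamma}$ surface bounded by a single $C^{1,\gamma}$ curve, for any $\gamma<1/2$. Along this front the stress intensity factors exist and are H\"older continuous, Griffith's criterion holds, and the sliding mode vanishes. Nothing is assumed about the topology of the crack.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

In the variational theory of brittle fracture of {\sc Francfort and Marigo} \cite{FM}, the displacement $u$ and the crack $K$ of a body $\Omega\subset\R^3$ minimize the \emph{Griffith energy}
\begin{equation}\label{eq:G}
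\int_{\Omega\setminus K}\mathbb Ce(u):e(u)\,dX+\HH^2(K),\qquad e(u)=\tfrac12(\nabla u+\nabla u^T).
\end{equation}
The existence theory \cite{DM,CCI,CC} yields a closed rectifiable set $K$. Classical fracture mechanics starts from a much more specific object: a surface that ends along a curve, the \emph{front}, where the stress has an inverse square root singularity. Its fracture criteria are stated in terms of the coefficients of this singularity. We address the question whether minimizers of \eqref{eq:G} have fronts of this kind.

Most of the known regularity theory is planar. {\sc Babadjian, Iurlano, and Lemenant} \cite{BIL} treated flat connected cracks. {\sc Friedrich, Labourie, and Stinson} \cite{FLS}, whose paper is our starting point, removed the topological assumption, and in \cite{FLS3} they bounded the dimension of the singular set. {\sc Labourie, Lemenant, and Nahon} \cite{LLN} described connected planar cracks, including their tips, by means of a monotonicity formula for the Airy function. In higher dimensions, {\sc Labourie and Lemenant} proved regularity where the crack is flat and separates a ball \cite{LL1}, and they developed a theory of limits \cite{LL2}. None of these results gives regularity at a front in $\R^3$.

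For the scalar Mumford--Shah functional, planar tips were analyzed in \cite{BD,DFG}, and the planar conjecture has recently been settled \cite{Dea,OAI}. In dimension three, see \cite{Lem} for regularity near minimal cones and \cite{Dav,LM} for questions and partial results on fronts. If the crack is constrained to a fixed plane and opens normally, the problem becomes the thin one-phase problem, whose flat free boundaries are regular \cite{CRS,DR}.

\smallskip\noindent\textbf{An epsilon-regularity result at the front.}
Let $H$ be a half-plane and let $U$ be the opening-mode (mode I) field of $H$ at critical intensity. The precise form of the following statement is Theorem \ref{th:main}.

\begin{theorem*}
Let $\mathbb C$ be isotropic with Poisson ratio $0\le\nu<1/3$, and let $0<\gamma<1/2$. If a minimizer $(u,K)$ of \eqref{eq:G} is sufficiently close to $(U,H)$ in a ball, then in a smaller ball $K$ is a $C^{1,\gamma}$ surface with $C^{1,\gamma}$ boundary. At each point of the front the blow-up is unique, and it is a combination of modes I and III with critical energy release rate.
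\end{theorem*}

The hypothesis allows microcracks, ligaments, steps, and overlapping facets at arbitrarily small scales. The theorem shows that none of them occurs. In particular, a small tearing (mode III) load does not break the front into segments; compare the linear stability analysis in \cite{LKL}. The hypothesis holds for all minimizers associated with an open set of Dirichlet data, see Corollary \ref{cor:dir}.

\smallskip\noindent\textbf{Strategy of the proof.}
We have no monotonicity formula and no maximum principle. There is also no usable Euler--Lagrange equation near the front, because Korn's inequality is not available there. We follow the front along dyadic intervals and call an interval \emph{bad} once the minimizer stops resembling $(U,H)$ at that place and scale. Let $m$ be the normalized sum of the squared lengths of the maximal bad intervals. We prove two estimates:
\[
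\text{distance to a straight front}\ \lesssim\ m^{3/4},\qquad
m\ \lesssim\ (\text{distance to a straight opening front})^2 .
\]
Their combination is superlinear, and after a blow-up it forces $m=0$.

The first estimate is linear. It rests on a Liouville theorem, in which we recover the perturbation formulas of {\sc Rice} \cite{Rice}, {\sc Gao and Rice} \cite{GR}, and {\sc Movchan, Gao, and Willis} \cite{MGW}. The second is variational. It rests on an integral-geometric inequality that reduces \eqref{eq:G} to one-dimensional thin one-phase problems. In both, competitors are glued along a surface that crosses the front at only two well-chosen points. The uncontrolled part of the crack is then translated or replaced as a whole, and is never deformed.

Several devices are borrowed. Stopping times and the bad mass come from \cite{Lem,LL1,FLS}. Following \cite{FLS}, we use a large normalized jump in place of a separation hypothesis. The linear estimate is in the spirit of {\sc Simon}'s scaling method \cite{Sim}, and its bookkeeping uses almost diagonal matrices \cite{FJ}. Combining a strict minimality inequality with a linearization goes back to {\sc Evans} \cite{Ev}.

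\smallskip\noindent\textbf{Organization of the paper.}
Section \ref{sec:2} contains the definitions and the results. Section \ref{sec:3} provides three tools. The main theorem is proved in Section \ref{sec:4}, which begins with the statements of the intermediate steps. Regularity away from the front is treated in the appendix.

\section{Basic notions and main results}\label{sec:2}

\subsection{Basic notions}
We write $X=(x,y,z)$ and $X'=(x,y)=(r\cos\vartheta,r\sin\vartheta)$ with $|\vartheta|\le\pi$. We set $H=\{y=0,\ x\le0\}$ and $\ell=\{r=0\}$. A \emph{rigid motion} is an affine map with skew gradient. The jump $[u]$ is the upper trace minus the lower trace, and $|D|$ is the square root of $-\Delta$. Constants may depend on $\nu$ and on the exponent $\gamma$ without further mention.

\smallskip\noindent\textbf{The energy.}
We fix $\nu\in[0,1/3)$ and put
\[
\mathbb C\xi=(1-\nu)\Big(\xi+\frac{\nu}{1-2\nu}(\tr\xi)\,\mathrm{Id}\Big),\qquad W(\xi)=\mathbb C\xi:\xi,\qquad\sigma(u)=\mathbb Ce(u),
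\]
and $\G(u,K;B)=\int_BW(e(u))\,dX+\HH^2(K\cap B)$. Any isotropic tensor with Poisson ratio $\nu$, and any toughness, reduce to this case after multiplying $u$ by a constant.

\smallskip\noindent\textbf{Minimizers.}
We call $(u,K)$ a \emph{minimizer} in an open set $\Omega$ if $u\in GSBD^2_{\rm loc}(\Omega)$ minimizes $\G(u,J_u;\cdot)$ under compactly supported perturbations and $K=\Omega\cap\overline{J_u}$. By \cite{CCI}, see also \cite{FLS2}, $\HH^2(K\setminus J_u)=0$, and
\begin{equation}\label{eq:ahl}
\HH^2(K\cap B(X,s))\ge C^{-1}s^2,\qquad\G(u,K;B(X,s))\le Cs^2
\end{equation}
whenever $B(X,s)\subset\Omega$, with $X\in K$ for the first bound. In particular $K$ is rectifiable. If $L$ is closed, $v\in W^{1,2}_{\rm loc}(\Omega\setminus L)$, and $(v,L)$ has finite energy, then $v\in GSBD^2$ and $J_v\subset L$ up to a null set. Such pairs may thus be used as competitors. \emph{Rescaling} means passing to $(s^{-1/2}u(X+s\,\cdot),\,s^{-1}(K-X))$.

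\smallskip\noindent\textbf{Limits.}
Pairs $(u_n,K_n)$ \emph{converge} to $(u,K)$ if $K_n\to K$ locally in the Hausdorff distance and, in each component of $\Omega\setminus K$, $u_n\to u$ in $L^2_{\rm loc}$ after subtracting rigid motions. A \emph{topological minimizer} is a pair of locally finite energy, with $K$ equal to the support of $\HH^2|_K$, that is minimal among those competitors in balls $B\Subset\Omega$ which keep separated any two points outside $B$ that $K$ separates. We use the following facts from \cite[Theorem 2.7 and Lemma 3.3]{LL2}. A sequence of topological minimizers has a convergent subsequence. The limit is a topological minimizer and satisfies \eqref{eq:ahl}, and the elastic energies converge on balls. If they tend to zero, the limit crack is a minimal set; in particular it minimizes area under deformations.

\smallskip\noindent\textbf{The three modes.}
Let $A=4/\sqrt\pi$. We denote by $U_1,U_2,U_3$ the classical $z$-independent, $\frac12$-homogeneous solutions of $\Div\sigma=0$ in $\R^3\setminus H$ with traction-free faces and jumps
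\[
[U_1]=A\sqrt{-x}\,e_y,\qquad[U_2]=A\sqrt{-x}\,e_x,\qquad[U_3]=A(1-\nu)^{-1/2}\sqrt{-x}\,e_z .
\]
Each has energy release rate one. The opening mode is
\[
U:=U_1=\frac{\sqrt{r/\pi}}{2(1-\nu)}\,(3-4\nu-\cos\vartheta)\big(\cos\tfrac\vartheta2,\ \sin\tfrac\vartheta2,\ 0\big).
\]
Its in-plane stress has the Airy function $\frac A6r^{3/2}\cos^3\frac\vartheta2$, and $\sigma_{zz}=\nu(\sigma_{xx}+\sigma_{yy})$. Hence
\begin{equation}\label{eq:face}
\sigma(U)=0\quad\text{on both faces of }H.
\end{equation}

\smallskip\noindent\textbf{Models.}
A \emph{model} is a vector $M=(a_0,a_1,b_0,b_1,c,\kappa)\in\R^6$ with $|\kappa|<1$. Its \emph{front} is the line $\{(a_0+a_1z,\,b_0+b_1z,\,z)\}$. Its crack $H_M$ is the graph of
\[
y=\psi_M(x,z)=b_0+b_1z+c\,(x-a_0-a_1z)\quad\text{over }\{x\le a_0+a_1z\}.
\]
If $p=(a_0,b_0,0)$ and $O$ is the rotation with $H_M=p+OH$ and $Oe_z\cdot e_z>0$, its displacement is
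\[
U_M(X)=O\big(\sqrt{1-\kappa^2}\,U_1+\kappa U_3\big)\big(O^T(X-p)\big).
\]
When we compare $U_M$ with a function that jumps across a graph near $H_M$, we continue $U_M$ analytically from each side up to that graph. This is possible away from the front.

\subsection{Main results}

\begin{theorem}[Epsilon-regularity at the front]\label{th:main}
Let $\nu\in[0,1/3)$ and $\gamma\in(0,1/2)$. There are $\eps_0,\rho_0>0$ and $C\ge1$ with the following property. Let $(u,K)$ be a minimizer in $B(0,1)$ such that
\begin{equation}\label{eq:hyp}
\sup_{B(0,1/2)}|\dist(\cdot,K)-\dist(\cdot,H)|+\int_{B(0,1)}|e(u)-e(U)|^2\,dX\le\eps_0 .
\end{equation}
Then there are functions $a$ and $\psi$, with $C^{1,\gamma}$ norms at most $C$, such that
\[
K\cap B(0,\rho_0)=\{y=\psi(x,z),\ x\le a(z)\}\cap B(0,\rho_0),
\]
and $\psi$ is smooth in $\{x<a(z)\}$. Moreover, there is a $C^{0,\gamma}$ family of models $M_z$, with $H_{M_z}$ tangent to $K$ at the front point $p(z)=(a(z),\psi(a(z),z),z)$, such that
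\begin{equation}\label{eq:exp}
|e(u)(X)-e(U_{M_z})(X)|\le C|X-p(z)|^{\gamma-1/2}\quad\text{for }X=(x,y,z)\in B(0,\rho_0)\setminus K.
\end{equation}
\end{theorem}

\begin{corollary}[An open set of data]\label{cor:dir}
There is $\eps>0$ such that the following holds. Let $\|g-U\|_{H^1(B(0,2)\setminus H)}\le\eps$, and let $u$ minimize $\G(u,J_u;B(0,2))$ among the functions in $GSBD^2$ that equal $g$ outside $B(0,1)$. Then the conclusion of Theorem \ref{th:main} holds for $u$.
\end{corollary}

\begin{remark}
(i) By \eqref{eq:exp}, the blow-up at $p(z)$ is unique, with normalized stress intensity factors $(\sqrt{1-\kappa(z)^2},\,0,\,\kappa(z))$. This contains Griffith's criterion and the principle of local symmetry.

(ii) The theorem is invariant under rescaling, rotation, and $u\mapsto-u$. It therefore applies near any point where \emph{one} blow-up is an opening front.

(iii) Minimizers as in Corollary \ref{cor:dir} exist by \cite{CC}. The data may contain all three modes, and the crack need not be planar.

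(iv) The restriction on $\nu$ is needed only for Proposition \ref{prop:cal}. We make no claim for other Poisson ratios, for fronts with a large tearing component, or for almost-minimizers.
\end{remark}

\section{Preliminaries}\label{sec:3}

\subsection{Regularity away from the front}

\begin{proposition}\label{prop:flat}
Let minimizers $(u_n,K_n)$ converge to $(U,H)$ in $\Omega$, where $\Omega$ is $\R^3$ or a ball centered on $\ell$. Let $V\Subset\Omega\setminus\ell$. Then, for large $n$, $K_n$ coincides in $V$ with a graph $y=\psi_n(x,z)$. For every $j$ we have $\psi_n\to0$ in $C^j$ and $\|e(u_n)-e(U)\|_{C^j(V\setminus K_n)}\to0$.
\end{proposition}

Since $K_n$ is not known to separate, this does not follow from \cite{LL1}. We prove it in Appendix \ref{app}.

\subsection{An energy inequality}
For $|\varphi|<\pi/2$ and $t\in\R$, set
\[
n=(\cos\varphi,\sin\varphi,0),\qquad\tau=(-\sin\varphi,\cos\varphi,0),\qquad\xi=\tau+te_z .
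\]
Let $N_L(\varphi,t,p,q)$ be the number of points of a set $L$ on the line $pn+qe_z+\R\xi$. If $L$ is rectifiable with unit normal $n_L$, the area formula gives
\begin{equation}\label{eq:area}
\iint N_L\,dp\,dq=\int_L|n_L\cdot\xi|\,d\HH^2 .
\end{equation}
We use the even probability measure
\[
\varpi=(1-3\nu)\delta_0+3\nu\,\frac8{3\pi}\frac{dt}{(1+t^2)^3},\qquad\text{which satisfies }\int t^2\,d\varpi=\nu .
\]
For unit vectors $\omega$ let $\Gamma(\omega)=\frac2\pi\iint\cos\varphi\,|\omega\cdot\xi|\,d\varphi\,d\varpi$. By the Cauchy--Schwarz inequality, $\Gamma(\omega)^2\le1-(1-2\nu)\omega_z^2$. Its equality case shows that $\Gamma(\omega)=1$ exactly for $\omega=\pm e_y$. We define the \emph{excess} of a pair in a set $B$ by
\begin{multline*}
\Exc(v,L;B)=\int_B|e(v)e_z|^2\,dX+\int_{L\cap B}(1-\Gamma(n_L))\,d\HH^2\\
+\iiint\cos\varphi\,\big(N_{L\cap B}(\varphi,0,p,q)-1\big)_+\,dp\,dq\,d\varphi .
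\end{multline*}
It is superadditive on disjoint sets. We write $\Exc_O$ for the excess computed in the frame rotated by $O$. The last term detects overlaps. Suppose that $B'\subset B$ and that, for $\varphi$ in an interval $\Lambda$, every line of direction $\tau$ through $B'$ meets $L\cap B\setminus B'$. Then \eqref{eq:area} yields
\begin{equation}\label{eq:over}
\Exc(v,L;B)\ge\int_\Lambda\cos\varphi\int_{L\cap B'}|n_L\cdot\tau|\,d\HH^2\,d\varphi .
\end{equation}

\begin{proposition}[Energy inequality]\label{prop:cal}
Let $v\in GSBD^2_{\rm loc}(\R^3)$ and let $L\supset J_v$ be rectifiable with locally finite measure. If $(v,L)=(U,H)$ outside a compact subset of a ball $B$, then
\[
\Exc(v,L;\R^3)\le C\big(\G(v,L;B)-\G(U,H;B)\big).
\]
\end{proposition}

The proof uses the minimality of the half-line solution of the thin one-phase problem, cf.\ \cite{CRS}, for which we include a short argument. For functions on $\R$ put $\|g\|^2=\int g\,|D|g$.

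\begin{lemma}\label{lem:1d}
Let $a>0$ and $f_0(p)=a\sqrt{(-p)_+}$, and let $g\in H^{1/2}(\R)$ have compact support. Set $m=\int(1_{\{f_0+g\ne0\}}-1_{\{p<0\}})\,dp$. Then
\[
\|g\|^2-a\int_0^\infty g(p)\,p^{-1/2}\,dp+\frac\pi4a^2m\ge0 .
\]
\end{lemma}

\begin{proof}
For large $l$ let $\lambda=a/\sqrt{2l}$ and $F_l=\lambda\sqrt{(-2lp-p^2)_+}$. It is classical that $|D|F_l=\lambda$ on $(-2l,0)$ and $|D|F_l=\lambda-\lambda(p+l)(p^2+2lp)^{-1/2}$ for $p>0$. So $F_l$ minimizes $\Psi(f)=\|f\|^2-2\lambda\int f$ among the functions supported in $[-2l,0]$, with value $-\frac\pi8\lambda^2(2l)^2$. By scaling and symmetric decreasing rearrangement, $\Psi(f)\ge-\frac\pi8\lambda^2|\{f\ne0\}|^2$ for all $f$.

Fix a cut-off function $\zeta$ that equals one near $\{0\}\cup\operatorname{supp}g$, and put $g_l=g+\zeta(f_0-F_l)$. Then $|\{F_l+g_l\ne0\}|=2l+m$, and therefore
\[
\|g_l\|^2-2\lambda\int_0^\infty\frac{(p+l)\,g}{\sqrt{p^2+2lp}}\,dp=\Psi(F_l+g_l)-\Psi(F_l)\ge-\frac\pi8\lambda^2(4lm+m^2).
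\]
Since $g_l\to g$ in $H^{1/2}$, the lemma follows as $l\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cal}]
Let $G=e(v)-e(U)$, a compactly supported $L^2$ field, and set
\[
g(\varphi,t,p,q)=-\int_\R G(pn+qe_z+s\xi)\,\xi\cdot\xi\,ds,\qquad a=A\sqrt{\cos\varphi}.
\]
Along this line $U\cdot\xi$ jumps by $f_0(p)=a\sqrt{(-p)_+}$. By slicing \cite{DM}, $f_0+g=0$ on almost every line that misses $L$. We apply Lemma \ref{lem:1d} in the variable $p$ and integrate against $d\mathsf m=(2\pi)^{-1}d\varphi\,d\varpi(t)\,dq$. Step 3 shows that $g\in H^{1/2}$ for almost all $(\varphi,t,q)$. We estimate the three terms in turn.

\emph{Step 1: The surface term.} We have $\frac\pi4a^2=4\cos\varphi$ and $1_{\{f_0+g\ne0\}}\le N_L-(N_L-1)_+$. By \eqref{eq:area},
\[
\int\frac\pi4a^2m\,d\mathsf m\le\int_{L\cap B}\Gamma(n_L)\,d\HH^2-\HH^2(H\cap B)-\iint4\cos\varphi\,(N_L-1)_+\,dp\,d\mathsf m .
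\]
Since $\varpi(\{0\})>0$, the last integral controls the overlap term of the excess.

\emph{Step 2: The linear term.} We claim that
\begin{equation}\label{eq:fib}
\sigma(U)(X)=\frac A{4\pi}\iint\sqrt{\cos\varphi}\,(X\cdot n)_+^{-1/2}\,\xi\otimes\xi\,d\varphi\,d\varpi .
\end{equation}
As $\int\xi\otimes\xi\,d\varpi=\tau\otimes\tau+\nu\,e_z\otimes e_z$, it suffices to compare Airy functions. That of the right-hand side is $\frac A{3\pi}\int\sqrt{\cos\varphi}\,(X\cdot n)_+^{3/2}\,d\varphi$. For $0<\vartheta<\pi$, the substitution $s=\cos(\vartheta-\varphi)/\cos\varphi$ turns this into
\[
\frac A{3\pi}\,r^{3/2}\sin^3\vartheta\int_0^\infty\frac{s^{3/2}\,ds}{(s^2-2s\cos\vartheta+1)^2}=\frac A6\,r^{3/2}\cos^3\frac\vartheta2 .
\]
Here we differentiated the identity $\int_0^\infty s^{1/2}(s^2-2sw+1)^{-1}ds=\pi(2-2w)^{-1/2}$ in $w$. By symmetry \eqref{eq:fib} follows. Fubini's theorem now gives
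\[
-\int a\int_0^\infty g\,p^{-1/2}\,dp\,d\mathsf m=2\int\sigma(U):G\,dX .
\]

\emph{Step 3: The quadratic term.} The Fourier transform of $g$ in $(p,q)$, at $(k_p,k_z)$, is $-\widehat G(k)\xi\cdot\xi$ with $k=k_pn-tk_z\tau+k_ze_z$. The map $(\varphi,k_p)\mapsto k'$ has Jacobian $|k_p|$. Thus
\[
\int\|g\|^2\,d\mathsf m=\frac1{(2\pi)^3}\int\mathcal Q(k)\,dk,\qquad\mathcal Q(k)=\int\sum_{\varphi:\ \xi\perp k}|\widehat G(k)\xi\cdot\xi|^2\,d\varpi(t).
\]
Fix $k$ with $k'\ne0$ and $k_z\neq0$, and set $\mu=|k'|/|k|$. Choose an orthonormal basis $\omega_1,\omega_2,\omega_3$ with $\omega_3=k/|k|$, $\omega_1\perp e_z$, and $\omega_2\cdot e_z=\mu$. Let $G_{ij}$ be the entries of $\widehat G(k)$ in this basis, and let $\eta=(G_{ij})_{i,j\le2}$.

The Dirac mass contributes $(1-3\nu)|G_{11}|^2$ to $\mathcal Q$. For the other part of $\varpi$, parametrize the directions in $k^\perp$ by $\omega=\cos s\,\omega_1+\sin s\,\omega_2$ with $0<s<\pi$. Then $\arctan t=\pm\arcsin(\mu\sin s)$ and $|\xi|^2=1+t^2$. So this part contributes
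\[
\frac{8\nu}\pi\int_0^\pi|\eta\,\omega\cdot\omega|^2\frac{\mu|\cos s|\,ds}{\sqrt{1-\mu^2\sin^2s}}
\le\frac{8\nu\mu}\pi\int_0^\pi|\eta\,\omega\cdot\omega|^2\,ds=\nu\mu\big(2|\eta|^2+|\tr\eta|^2\big).
\]
On the other hand, completing the square in $G_{33}$ in the Hermitian form $W$ gives
\begin{multline*}
W(\widehat G)=(1-3\nu)|\eta|^2+\nu\big(2|\eta|^2+|\tr\eta|^2\big)\\
+2(1-\nu)\big(|G_{13}|^2+|G_{23}|^2\big)+\frac{(1-\nu)^2}{1-2\nu}\Big|G_{33}+\frac{\nu\tr\eta}{1-\nu}\Big|^2 .
\end{multline*}
Since $0\le\nu<1/3$, the difference $W(\widehat G)-\mathcal Q$ controls $|\widehat G\omega_2|^2$, $|G_{13}|^2$, the last square, and $\nu(1-\mu)|\eta|^2$. It therefore controls $|\widehat G\omega_2|^2+(1-\mu^2)|\widehat G\omega_3|^2$, and hence $|\widehat Ge_z|^2$. As $Ge_z=e(v)e_z$, we obtain
\[
\int\|g\|^2\,d\mathsf m\le\int W(G)\,dX-C^{-1}\int|e(v)e_z|^2\,dX .
\]
Adding the three steps and using $W(e(v))-W(e(U))=W(G)+2\sigma(U):G$ concludes the proof.
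\end{proof}

\subsection{The flux}
Let $\chi$ be a cut-off function, and let $(v,L)$ be a pair for which the integrals below converge. Its \emph{flux} is $\F=(\F_x,\F_y,\F_z,\F_0)\in\R^6$, where
\[
\F_i=\int\big(W(e(v))\,\partial_i\chi-2\,\sigma(v)\nabla\chi\cdot\partial_iv\big)\,dX+\int_L\Div_L(\chi e_i)\,d\HH^2,\qquad\F_0=\int\sigma(v)\nabla\chi\,dX .
\]
Thus $\F_i$ is the derivative of the energy under the deformation $\mathrm{id}+t\chi e_i$. For the pair $(\sum\kappa_iU_i,H)$, the classical formulas for the $J$-integrals \cite{Che} read
\begin{equation}\label{eq:J}
\F=\big(1-\kappa_1^2-\kappa_2^2-\kappa_3^2,\ \ 2\kappa_1\kappa_2,\ \ 0,\ \ 0\big)\int_\ell\chi\,dz .
\end{equation}
In particular, every model has zero flux.

We need cut-off functions with two singular points. Let $q_1,q_2$ be two points, called \emph{vertices}, at distance $h$. Let $d$ be the distance to $\{q_1,q_2\}$, and let $r$ be the distance to the line through them. We take $\chi_{q_1,q_2}$ with values in $[0,1]$ and $|\nabla^j\chi_{q_1,q_2}|\le C_jd^{-j}$. We require that it equal one on the part of $\{r\le d/10\}$ between the vertices, and that it vanish on the rest of $\{r\le d/10\}$ and on $\{d\ge2h\}$. We choose all these functions as similar copies of a single axially symmetric one. By approximation, \eqref{eq:J} holds for them as well.

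\section{Regularity of the front: Proof of Theorem \ref{th:main}}\label{sec:4}

\subsection{Main auxiliary steps and general proof strategy}
We fix exponents
\[
\gamma<\alpha<\tfrac12,\qquad\theta=\tfrac78,
\]
and rescale so that $(u,K)$ is a minimizer in $B(0,2000)$. Let $\DD$ be the family of dyadic intervals $J\subset[-4,4)$ of length $|J|\le1$. We write $z_J$ for the center of $J$ and $\widehat J$ for its parent. On $\R^6$ we use the norms
\[
|M|_J=\frac{|a_0+a_1z_J|+|b_0+b_1z_J|}{|J|}+\lambda(M),\qquad\lambda(M)=|a_1|+|b_1|+|c|+|\kappa| .
\]

\noindent\textbf{Deviation from a model.}
Consider the shell
\[
Q=\big\{\tfrac1{100}<\max(|x|,|y|)<100,\ |z|<100\big\}.
\]
Let $J\in\DD$ and let $p$ be a point at height $z_J$. The model $M^p=(p_x,0,p_y,0,0,0)$ is the translate of $(U,H)$ whose front contains $p$. We call $M$ \emph{admissible} if $|M-M^p|_J\le10^{-5}$. After rescaling to $p=0$ and $|J|=1$, we set
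\[
\dev_{p,J}(M)=\|\psi-\psi_M\|_{C^2(H\cap Q)}+\|e(u)-e(U_M)\|_{C^1(Q\setminus K)}
\]
if $K\cap Q$ is the graph of a function $\psi$ over $H\cap Q$. Otherwise we set $\dev_{p,J}(M)=\infty$. Nothing is required in the core of the shell.

\smallskip\noindent\textbf{Good and bad intervals.}
Let $\delta>0$ be small. An interval $J$ of length one is \emph{good} if $\dev_{p_J,J}(M^{p_J})\le\delta$ for $p_J=(0,0,z_J)$. A shorter interval $J$ is \emph{good} if $\widehat J$ is good and the same inequality holds for some point $p_J$ at height $z_J$ with $|p_J'-p_{\widehat J}'|\le|J|$. We fix such a point and put $Q_J=p_J+|J|Q$. All other intervals are \emph{bad}. A bad interval with a good parent is \emph{maximal}.

For good $J$, let $E(J)$ be the minimum of $\dev_{p_J,J}$ over the admissible models, and let $M_J$ attain it. Then $E(J)\le\delta$. For bad $J$ we set $E(J)=1$.

\begin{lemma}\label{lem:comp}
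Let $J,J'$ be good, and suppose that $J'=\widehat J$ or that $J,J'$ are adjacent and of equal length. Then
\[
|M_J-M_{J'}|_J\le C\big(E(J)+E(J')\big),\qquad|M_J-M^{p_J}|_J+|J|^{-1}|p_J'-p_{J'}'|\le C\delta .
\]
\end{lemma}

\begin{proof}
Rescale to $p_J=0$ and $|J|=1$. Consider the map $M\mapsto e(U_M)|_{B(10e_x,1)}$ on the compact set $\{|a_0|,|b_0|\le3,\ \lambda(M)\le10^{-4}\}$. It is injective: by analytic continuation the strain determines the line on which it blows up, and then it determines $c$ and $\kappa$. Its differential is injective for the same reason. So the map is bi-Lipschitz onto its image.

If $|p_J'-p_{J'}'|\le1$, the ball $B(10e_x,1)$ lies in both shells, and the estimates follow. This condition holds by definition when $J'=\widehat J$. For adjacent intervals it follows by induction from the estimate for their parents, if $\delta$ is small.
\end{proof}

\noindent\textbf{Averages over scales and positions.}
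Let $D(I,J)=|I|+|J|+\dist(I,J)$, and define
\[
\T(I,J)=\frac{|I|^\alpha|J|^{1+\theta}}{D(I,J)^{1+\theta+\alpha}},\qquad
\T'(I,J)=\frac{|I|^\gamma|J|^{7/4}}{D(I,J)^{7/4+\gamma}} .
\]
We regard these as matrices acting on functions on $\DD$, and set $S=\T E$. Note that $E\le CS$. We will use
\begin{equation}\label{eq:ker}
\T\le\T',\qquad\T'1\le C,\qquad\T\T'\le C\,\T' .
\end{equation}
The last two bounds follow by grouping intervals according to the dyadic size of $D$, because $\sum_{D(I,J)\le t}|J|^s\le C_st^s$ for $s>1$. Indeed, in $\sum_J\T(I,J)\T'(J,I')$ put $D=D(I,I')$. The terms with $D(J,I')\ge D/2$ add up to at most
\[
C|I|^\alpha|I'|^{7/4}D^{-7/4-\gamma}\sum_{t\ge|I|}t^{\gamma-\alpha}.
\]
The others have $D(I,J)\ge D/2$ and add up to at most
\[
C|I|^\alpha|I'|^{7/4}D^{-1-\theta-\alpha}\sum_{t\le D}t^{\theta-3/4}.
\]
Both expressions are bounded by $C\T'(I,I')$. Here and in Subsection \ref{sec:mainproof}, sums over $t$ are dyadic.

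The first main step is proved in Subsections \ref{sec:two}--\ref{sec:imp}.

\begin{proposition}[Improvement of the deviation]\label{prop:imp}
For every $\eta>0$ there is $\eps_1>0$ such that the following holds. If $\delta\le\eps_1$, $I\subset[-2,2]$, $|I|\le\eps_1$, and $S(I)\le\eps_1$, then $E(I)\le\eta S(I)$.
\end{proposition}

We fix $\eta=1/(2C)$ with $C$ from \eqref{eq:ker}, then $\eps_1$, and then $\delta\le\eta\eps_1$, small enough also for Lemmas \ref{lem:comp}, \ref{lem:two}, and \ref{lem:bad}. From now on constants may depend on these choices, except in Subsection \ref{sec:imp}. Call $J$ \emph{outer} if $|J|>\eps_1$ or $J\not\subset[-2,2]$, and put
\[
F=1_{\rm bad}+E\,1_{\rm outer}.
\]

\begin{corollary}[Linear estimate]\label{cor:lin}
We have $E+S\le C\,\T'F$ on $\DD$.
\end{corollary}

\begin{proof}
We claim that $E\le\eta\T E+C\T F$. For outer $I$ this is trivial. If $I$ is not outer and $S(I)\le\eps_1$, it is Proposition \ref{prop:imp}. If $S(I)>\eps_1$, then $\T1_{\rm bad}(I)\ge\eps_1/2$, since good intervals contribute at most $\eps_1/2$ to $S(I)$; the claim then follows from $E\le1$. Iterating the claim and using \eqref{eq:ker} gives $E\le C\T'F$. Applying $\T$ gives the bound for $S$.
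\end{proof}

The second main step is proved in Subsection \ref{sec:bad}.

\begin{proposition}[Control of the bad mass]\label{prop:mass}
There is $\eps_2>0$ such that the following holds. Let $I\subset[-2,2]$ be good, with $|I|\le\eps_2$ and $S(I)+\lambda(M_I)\le\eps_2$. Then
\[
\sum_J|J|^2\le C|I|^2\big(S(I)+\lambda(M_I)\big)^2,
\]
where the sum runs over the maximal bad intervals $J\subset I$ with $|J|\le\eps_2|I|$.
\end{proposition}

The term $\lambda(M_I)$ contains the tearing component, which does not decay at small scales. For this reason we combine the two estimates only after a blow-up in which it disappears.

\subsection{Absence of bad intervals and proof of the main results}\label{sec:mainproof}

\begin{lemma}\label{lem:nobad}
If $\eps_0$ in \eqref{eq:hyp} is small enough, no bad interval meets $[-\frac12,\frac12]$.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence of minimizers for which the left-hand side of \eqref{eq:hyp} tends to zero. They converge to $(U,H)$. By Proposition \ref{prop:flat}, each fixed $J$ is good for large $n$, with $E_n(J)\to0$ and $\lambda(M_{n,J})\to0$. So the largest length $s_n$ of a bad interval tends to zero.

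\emph{Step 1: Choice of a bad interval.} Start with a bad interval $J$ that meets $[-\frac12,\frac12]$. If there is a bad $J'$ with $|J'|\ge2|J|$ and $|J'|>\sqrt{s_n}\,D(J,J')^2$, replace $J$ by $J'$ and repeat. The lengths at least double, so the process stops, and the total displacement is at most $Cs_n^{1/4}$. We obtain a bad interval $J_n\subset[-1,1]$ such that
\begin{equation}\label{eq:sel}
|J|\le\max\big(|J_n|,\ \sqrt{s_n}\,D(J,J_n)^2\big)\quad\text{for every bad }J.
\end{equation}
In particular, the strict ancestors of $J_n$ are good. Let $I$ be one of them. By dominated convergence, outer intervals contribute $o(1)|I|^\gamma$ to $\T'F(I)$. By Corollary \ref{cor:lin} and \eqref{eq:sel},
\[
E_n(I)\le o(1)|I|^\gamma+C\sum_{|I|\le t\le16}\Big(\frac{|I|}t\Big)^\gamma\Big(\frac{|J_n|+\sqrt{s_n}\,t^2}t\Big)^{3/4}
\le o(1)|I|^\gamma+C\Big(\frac{|J_n|}{|I|}\Big)^{3/4}.
\]
Summing over ancestors with Lemma \ref{lem:comp} gives, uniformly in $I$,
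\begin{equation}\label{eq:drift}
\lambda(M_{n,I})\le o(1)+C(|J_n|/|I|)^{3/4}.
\end{equation}

\emph{Step 2: Passage to the limit.} Rescale so that $J_n=[0,1)$. Along a subsequence the rescaled families $\DD$ converge to a dyadic grid of $\R$. For each interval $I$ of this grid, we may assume that its status is eventually constant and that $E_n(I)$ and, for good $I$, $\lambda(M_{n,I})$ converge. Denote the limits by $E(I)$ and $\lambda(I)$.

The rows of $\T$ and $\T'$ have uniformly small tails, and the outer intervals escape to infinity. So Corollary \ref{cor:lin} holds in the limit with $F=1_{\rm bad}$, and Proposition \ref{prop:mass} holds as well. The interval $[0,1)$ is bad, and by \eqref{eq:sel} all bad intervals have length at most one. Hence $E(I)\le C|I|^{-3/4}$ for $|I|\ge2$. By \eqref{eq:drift}, $\lambda$ tends to zero along the ancestors of $[0,1)$. The large ancestors of any interval are equal or adjacent to these. Lemma \ref{lem:comp} thus gives
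\begin{equation}\label{eq:lam}
\lambda(I)\le C\sum_{I'\supset I}E(I')\quad\text{for }|I|\ge2 .
\end{equation}

\emph{Step 3: Bootstrap.} For dyadic $R\ge2$ let
\[
m(R)=\sup_{|I|=R}\ R^{-2}\sum_{J\subset I\text{ maximal bad}}|J|^2 .
\]
Then $R^{-2}\le m(R)\le R^{-1}$. If $|I|=t\ge2$, summing over descendants and using H\"older's inequality yields
\[
\sum_{J\subset I\text{ bad}}|J|^{7/4}\le C\sum_{J\subset I\text{ maximal bad}}|J|^{7/4}\le Ct^{1/4}\big(t^2m(t)\big)^{3/4}.
\]
Hence $S(I)\le C\sum_{t\ge R}(R/t)^\gamma m(t)^{3/4}$ when $|I|=R$.

Suppose that $m(R)\le CR^{-p}$ for all $R$. With \eqref{eq:lam} we get $S(I)+\lambda(I)\le CR^{-3p/4}$. Proposition \ref{prop:mass} then gives $m(R)\le CR^{-3p/2}$, first for large $R$ and hence for all $R$. Starting from $p=1$, two such steps give $m(R)\le CR^{-9/4}$. This contradicts $m(R)\ge R^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
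Let $I\subset[-\frac14,\frac14]$. By Lemma \ref{lem:nobad}, $D(I,J)$ is bounded below on the support of $F$. So $E(I)\le C|I|^\gamma$ by Corollary \ref{cor:lin}. By Lemma \ref{lem:comp}, $M_I$ converges to a model $M_z$ as $I$ shrinks to a point $z$, and $|M_I-M_z|_I\le C|I|^\gamma$ for $z\in I$. Consequently $|M_z-M_{\tilde z}|_I\le C|I|^\gamma$ if $z\in I$ and $|z-\tilde z|\le|I|$.

Let $p(z)$ be the point of the front of $M_z$ at height $z$, and let $a(z)$ be its first coordinate. The last estimate says that $z\mapsto M_z$ is $C^{0,\gamma}$ and that $p$ is a $C^{1,\gamma}$ curve, tangent at $p(z)$ to the front of $M_z$.

The shells $Q_I$ with $I\ni z$ cover the disc $\{r<50\}$ at height $z$, except for $p(z)$. Since $K$ is closed, its slice at this height consists of $p(z)$ and a graph $y=\psi(x,z)$ over $\{x<a(z)\}$. The bound on $E$ gives \eqref{eq:exp}, and also
\[
|\nabla\psi(x,z)-\nabla\psi_{M_z}|+(a(z)-x)\,|\nabla^2\psi(x,z)|\le C(a(z)-x)^\gamma .
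\]
Thus $\psi$ is $C^{1,\gamma}$ up to the boundary of $\{x<a(z)\}$. Smoothness in the interior follows from Schauder estimates for the system \eqref{eq:EL} below.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dir}]
Let $g_n\to U$ and let $u_n$ be corresponding minimizers. It suffices to verify \eqref{eq:hyp} along a subsequence. Comparing with $g_n$ gives $\limsup\G(u_n,J_{u_n})\le\G(U,H)$, with energies taken in $B(0,2)$.

By \cite{CC}, a subsequence converges almost everywhere to some $v\in GSBD^2$, outside a set on which $|u_n|\to\infty$ and on which we put $v=0$. Both terms of the energy are lower semicontinuous on open sets. Extend $v$ by $U$. By Proposition \ref{prop:cal}, $\Exc(v,J_v;\R^3)=0$.

So $J_v$ has normal $\pm e_y$. Applying \eqref{eq:over} to lines that meet $H$ far away shows that $J_v\subset\{y=0\}$ up to a null set. In both half-spaces we have $e(v-U)e_z=0$, hence $\partial_z^2(v-U)=0$, and hence $v=U$. In particular the exceptional set is null, and both terms of the energy converge. Therefore $e(u_n)\to e(U)$ in $L^2$ and $\HH^2|_{J_{u_n}}\rightharpoonup\HH^2|_H$. Together with \eqref{eq:ahl}, this gives \eqref{eq:hyp}.
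\end{proof}

\subsection{Cutting the front at two points}\label{sec:two}
We rescale so that a given interval $I$ has length one. We assume that the five unit intervals forming the concentric interval $5I$ belong to the rescaled family $\DD$. Put
\begin{equation}\label{eq:N}
N(z)=\sum_{J\ni z,\ |J|\le1}|J|^\theta E(J),\qquad\text{so that}\quad\int_{|z-z_I|<R}N\,dz\le C_R\,S(I).
\end{equation}

\begin{lemma}\label{lem:two}
Let $z_1<z_2$ be in $5I$, and suppose that
\[
N(z_1)+N(z_2)+\sum_{J\subset5I,\ |J|=1}E(J)\le\eps .
\]
Set $\rho=\eps^{9/8}$. If $\delta$ is small and $\eps>0$ is small, there are a model $M$ with $|M-M_I|_I\le C\eps$ and a rigid motion $\ra$ with the properties below. Here $C$ and the smallness of $\eps$ depend only on a lower bound for $z_2-z_1$. We denote by $q_1,q_2$ the points of the front of $M$ at heights $z_1,z_2$, and $h$, $d$, $r$, and $\chi=\chi_{q_1,q_2}$ refer to these vertices.
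\begin{enumerate}
\item[(i)] In $V=\{r>d/20,\ \rho/2<d<3h\}$, the set $K$ is the graph of a function $\psi$, and for $j\le2$
\[
|\nabla^j(\psi-\psi_M)|\le C\eps\,d^{1-\theta-j},\qquad|\nabla^j(u-\ra-U_M)|\le C\eps\,d^{1/2-\theta-j}.
\]
\item[(ii)] Let $\F^\rho$ be the flux with the integrals restricted to $\{d>\rho\}$. Then
\[
|\F^\rho(u-\ra,K)|+|\F^\rho(U_M,H_M)|\le C\rho\log(1/\rho).
\]
\item[(iii)] There is a pair $(v,L)$, with $L$ closed and rectifiable, that equals $(U_M,H_M)$ on $\{d>3h\}$ and equals $(u-\ra,K)$ on the part of $\{r<d/20,\ d>2\rho\}$ between the vertices. In large balls it satisfies
\[
\G(v,L)-\G(U_M,H_M)\le C\eps^2 .
\]
\end{enumerate}
If in addition $\lambda(M_I)\le\eps$, then $M$ can be chosen with $\kappa=0$.
\end{lemma}

\begin{proof}
(i) Note that $\eps\rho^{-\theta}=\eps^{1/64}$ is small. So all $J\ni z_i$ with $\rho/8\le|J|\le1$ are good, with $E(J)\le\eps|J|^{-\theta}$. Let $q_i$ be the point at height $z_i$ on the front of $M_J$, for the smallest such $J$. Let $M$ have its front through $q_1,q_2$ and the same $c$ and $\kappa$ as $M_I$. If $\lambda(M_I)\le\eps$, we may take $\kappa=0$ instead.

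We sum the estimates of Lemma \ref{lem:comp}, from small scales upwards for the position of the front and from the unit scale downwards for the other parameters. This gives $|M-M_J|_J\le C\eps|J|^{-\theta}$ for all these $J$. Each point of $V$ lies in one of their shells, with $|J|$ comparable to $d$. We obtain the bound for $\psi$, and $|\nabla^je(u-U_M)|\le C\eps d^{-1/2-\theta-j}$ for $j\le1$. The second derivatives of a vector field are linear combinations of the first derivatives of its strain. We integrate twice, starting from a point with $d\approx h$. Since $\theta>1/2$, this proves (i).

(ii) The bound for the model follows from \eqref{eq:J}, because the region $\{d<\rho\}$ contributes $O(\rho)$. Let $\tilde\chi=\chi\min(1,d/\rho)$, a $C/\rho$-Lipschitz function. Varying $u$ gives $\int\sigma(u)\nabla\tilde\chi=0$. Hence $|\F_0^\rho|\le C\rho^{3/2}$ by \eqref{eq:ahl}.

For the other components, replace $u-\ra$ by zero in the two balls $B(q_i,\rho)$, and replace the crack in them by their boundaries. Then transport the pair by $\mathrm{id}+t\tilde\chi e_i$, with $|t|=\rho/C$. Outside $V$ and the two balls this map is locally a translation, so it does not change the energy there. By (i),
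\[
\int_V|\nabla\chi|^2|\nabla(u-\ra)|^2\,dX+\int_{K\cap V}|\nabla\chi|^2\,d\HH^2\le C\log(1/\rho).
\]
Minimality gives $0\le t\F_i^\rho+C\rho^2\log(1/\rho)$ for both signs of $t$, which proves (ii).

(iii) Let $V_0=\{r\ge d/10,\ \rho\le d\le2h\}$. Put $\Phi=\mathrm{id}+\zeta(\psi-\psi_M)e_y$, where $\zeta$ is a cut-off function supported in $V$ near $H_M$, equal to one near $H_M\cap V_0$, and with $|\nabla\zeta|\le C/d$. By (i), $\Phi$ is a diffeomorphism and $\Phi^{-1}(K)=H_M$ in $V_0$. There, $w=(u-\ra)\circ\Phi-U_M$ satisfies
\begin{equation}\label{eq:w}
d^{-1}|\Phi-\mathrm{id}|+|\nabla\Phi-\mathrm{Id}|+d^{-1/2}|w|+d^{1/2}|\nabla w|\le C\eps d^{-\theta}.
\end{equation}
For each $\chi'\in\{\chi,1-\chi\}$ we build a pair as follows. In $V_0$ take $(U_M+\chi'w,H_M)$. In the balls $B(q_i,\rho)$ take the zero function, and add their boundaries to the crack. Elsewhere $\chi'\in\{0,1\}$; take the pull-back of $(u-\ra,K)$ by $\Phi$ where $\chi'=1$, and $(U_M,H_M)$ where $\chi'=0$. Finally transport the pair by $\mathrm{id}+\chi'(\Phi-\mathrm{id})$. Call the results $(v,L)$ for $\chi'=\chi$ and $(v^*,L^*)$ for $\chi'=1-\chi$.

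Consider
\[
\G(v,L)+\G(v^*,L^*)-\G(u,K)-\G(U_M,H_M),
\]
with each energy written in the coordinates before transport. The balls contribute $O(\rho^2)$, and outside the balls and $V_0$ the terms cancel. In $V_0$ the integrands are smooth functions of $\nabla(\chi'w)$ and $\nabla(\chi'(\Phi-\mathrm{id}))$, evaluated for $\chi'=\chi$, $1-\chi$, $1$, and $0$. The terms of order zero and one cancel. By \eqref{eq:w}, the remainder is at most
\[
C\eps^2\int_{V_0}d^{-1-2\theta}\,dX+C\eps^2\int_{V_0\cap H_M}d^{-2\theta}\,d\HH^2\le C\eps^2,
\]
since $\theta<1$. Minimality gives $\G(u,K)\le\G(v^*,L^*)$, and (iii) follows.
\end{proof}

\subsection{The linearized problem}
A \emph{linearized field} is a pair $w=(v,\psi)$, where $v$ is smooth in $\R^3\setminus H$ up to both open faces, $\psi$ is smooth on $H\setminus\ell$, and
\begin{equation}\label{eq:lin}
\Div\sigma(v)=0\ \text{ in }\R^3\setminus H,\qquad\sigma(v)e_y=0\ \text{ on the faces},\qquad\Delta\psi=0\ \text{ on }H\setminus\ell .
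\end{equation}
We identify $Z\in\R^6$ with the \emph{tangent field} $\frac d{dt}\big|_{t=0}(U_{tZ},\psi_{tZ})$. The two translation fields are $Z_1=(-\partial_xU,0)$ and $Z_2=(-\partial_yU,1)$. A rotation with skew matrix $B$ gives $v=BU-(BX\cdot\nabla)U$. By \eqref{eq:face}, $\partial_yU=-(\partial_xU_y)e_x$ on the faces. Hence the jump $f=[v]$ of the tangent field $(a_0,a_1,b_0,b_1,c,\kappa)$ is, with $\varrho=-x$,
\begin{equation}\label{eq:tjump}
f_x=-\tfrac A2\big((b_0+b_1z)\varrho^{-1/2}+c\,\varrho^{1/2}\big),\qquad f_y=\tfrac A2(a_0+a_1z)\varrho^{-1/2},\qquad f_z=O(\varrho^{1/2}).
\end{equation}

Let $\LL_{t,h}$ be the linearization of the flux at $(U,H)$, for the cut-off function with vertices $te_z$ and $(t+h)e_z$. By \eqref{eq:face} and the symmetry of $\chi$, its components are $\int\sigma(v)\nabla\chi$ and
\[
2\int\big(\sigma(U):e(v)\,\partial_i\chi-\sigma(v)\nabla\chi\cdot\partial_iU-\sigma(U)\nabla\chi\cdot\partial_iv\big)\,dX+\delta_{iy}\int_H\nabla\psi\cdot\nabla\chi\,d\HH^2 .
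\]
Because models have zero flux, $\LL_{t,h}$ vanishes on rigid motions and on the tangent fields $(0,0,0,0,c,\kappa)$.

Finally, let $\|w\|_{t,s}$ be the norm $\|\psi\|_{C^2}+\|e(v)\|_{C^1}$ on $\{\frac12<|X|<2,\ r>|X|/20\}$, computed after rescaling $B(te_z,s)$ to the unit ball.

\begin{proposition}[Liouville theorem]\label{prop:liou}
Let $w$ be a linearized field. Suppose that there are measurable functions $a,b,N$ on $\R$, with $|a|+|b|\le N$ and with $\int_{-R}^RN$ growing at most polynomially, such that:
\begin{enumerate}
\item[(L1)] $\|w-a(t)Z_1-b(t)Z_2\|_{t,s}\le N(t)s^{-\theta}$ for a.e.\ $t$ and all $s\le1$;
\item[(L2)] $\|w\|_{t,s}\le Cs^\alpha(1+|t|/s)^3$ for all $t$ and all $s\ge1$;
\item[(L3)] for each $h\in(0,\frac12)$ and a.e.\ $t$ we have $\LL_{t,h}(w-Z^{t,h})=0$, where $Z^{t,h}$ is the tangent field with $c=\kappa=0$ whose front interpolates $(a,b)$ at $t$ and $t+h$.
\end{enumerate}
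Then $w$ is a tangent field, up to a rigid motion.
\end{proposition}

\begin{proof}
The hypotheses are linear, and tangent fields satisfy them. They are preserved by convolution in $z$ with a Schwartz function. For (L3) this follows from Fubini's theorem, since the integrals converge absolutely by (L1). Call $w$ \emph{regularized} if it is such a convolution. In that case $a$ and $b$ are smooth, and $w$ and all its $z$-derivatives satisfy (L1)--(L3) for every $t$, with polynomials in place of $N$.

\emph{Step 1: Conditions at the front.} Let $w$ be regularized. The harmonic function $\psi$ has boundary values $b$, so it is smooth up to $\ell$. Put $v^\circ=v+a(z)\partial_xU+b(z)\partial_yU$. By (L1) and local elliptic estimates, $\nabla_{X'}^i\partial_z^je(v^\circ)=O(r^{-1/2-\theta-i})$. Integrating as in Lemma \ref{lem:two}(i) gives
\begin{equation}\label{eq:vo}
\nabla_{X'}^i\partial_z^jv^\circ=O(r^{-3/8-i})\quad\text{as }r\to0,\ \text{locally uniformly in }z.
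\end{equation}
Fix a height, say $z=0$. After subtracting a tangent field we may assume that $a$, $a'$, $b$, $b'$, and $\nabla\psi$ vanish at the origin.

On the slice $z=0$ we then have $v=v^\circ$, $\partial_zv=O(r^{-3/8})$, and $\partial_z^2v=O(r^{-1/2})$, with the corresponding bounds for derivatives in $X'$. So $v(\cdot,0)$ solves the plane and antiplane traction problems on the slit disc, with body force $O(r^{-11/8})$ and tractions $O(r^{-3/8})$. We use the standard asymptotics at a crack tip \cite{Wil,KMR}. The singular exponents are the multiples of $\frac12$. The exponent $0$ gives the constants and the fields $Y$ of a line force on $\ell$, and the exponent $\frac12$ gives $U_1,U_2,U_3$. The data correspond to the exponent $\frac58$. Hence
\begin{equation}\label{eq:asy}
v(\cdot,0)=\mathrm{const}+Y+\textstyle\sum_i\kappa_iU_i+O(r^{3/5}),
\end{equation}
and the gradient of the remainder is $O(r^{-2/5})$.

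Now take the vertices $0$ and $he_z$. The interpolating field $Z^{0,h}$ has slopes $O(h)$. On the support of $\nabla\chi$, its front differs from $(a,b)$ by $O(hd)$. Using also \eqref{eq:vo} and \eqref{eq:asy}, we see that the field $(\tilde v,\tilde\psi)=w-Z^{0,h}-(Y+\sum\kappa_iU_i,\,0)$ satisfies there
\[
|\nabla\tilde v|\le Ch^{1/10}d^{-1/2}(h/d)^\theta,\qquad|\nabla\tilde\psi|\le Ch .
\]
So $\LL_{0,h}(\tilde v,\tilde\psi)=o(h)$, and (L3) gives $\LL_{0,h}(Y+\sum\kappa_iU_i,\,0)=o(h)$. The force component of the last expression is $h$ times the line force. Thus $Y=0$. Linearizing \eqref{eq:J} at $(1,0,0)$ then gives $\kappa_1=\kappa_2=0$.

We add back the tangent field and use \eqref{eq:tjump}. At every height, the jump $f=[v]$ satisfies $f_z=O(\varrho^{1/2})$ and
\begin{equation}\label{eq:edge}
f_x=-\tfrac A2\big(b\,\varrho^{-1/2}+\partial_x\psi|_\ell\,\varrho^{1/2}\big)+o(\varrho^{1/2}),\qquad f_y=\tfrac A2\,a\,\varrho^{-1/2}+o(\varrho^{1/2}).
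\end{equation}
Moreover, $\sigma(v)=-a\,\partial_x\sigma(U)-b\,\partial_y\sigma(U)+O(r^{-1/2})$, locally uniformly in $z$. The singular terms exert no net force on circles around $\ell$. Therefore $\Div\sigma(v)=0$ in the sense of distributions in all of $\R^3$.

\emph{Step 2: Nonzero frequencies.} Let $w$ be regularized by a function whose Fourier transform has compact support in $(0,\infty)$; we now allow complex values. We show that $w=0$. Let $k=-i\partial_z$. Functions of $k$ act on $w$ as convolutions with Schwartz functions. By reflection and Liouville's theorem $\psi=e^{kx}b$, so
\begin{equation}\label{eq:psi}
\partial_x\psi|_\ell=kb .
\end{equation}
The distributional strain of $v$ is $e(v)+f\odot e_y\,\HH^2|_H$. We solve $\Div\sigma(v)=0$ by the Fourier transform. This gives the usual formula for the traction $g=\sigma(v)e_y$ on $\{y=0\}$, where $f_\parallel=(f_x,f_z)$:
\begin{equation}\label{eq:trac}
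-4g_y=|D|f_y,\qquad-4g_\parallel=(1-\nu)|D|f_\parallel-\nu\nabla|D|^{-1}\Div f_\parallel .
\end{equation}
Here $f$ is supported in $\{\varrho\ge0\}$ and $g$ in $\{\varrho\le0\}$.

Let $P=k+\partial_\varrho$ and $\bar P=k-\partial_\varrho$, so that $|D|=P^{1/2}\bar P^{1/2}$. Powers of $P$ preserve support in $\{\varrho\ge0\}$, and powers of $\bar P$ preserve support in $\{\varrho\le0\}$. Let $\phi$ be one of $f_y$, $\Div f_\parallel$, $\curl f_\parallel$. By \eqref{eq:trac}, $|D|\phi$ is supported in $\{\varrho\le0\}$. So $P^{1/2}\phi=\bar P^{-1/2}|D|\phi$ is supported on $\{\varrho=0\}$. Now
\[
\Div f_\parallel+i\curl f_\parallel=\bar P(f_x+if_z),\qquad\Div f_\parallel-i\curl f_\parallel=-P(f_x-if_z).
\]
It follows that $P^{1/2}f_y$, $P^{1/2}(f_x+if_z)$, and $P^{3/2}(f_x-if_z)$ are supported on $\{\varrho=0\}$. They are thus finite sums of terms $c_j(z)P^j\delta_0$.

We have $P^{-1/2}\delta_0=(\pi\varrho)^{-1/2}e^{-k\varrho}$ and $P^{-3/2}\delta_0=2(\varrho/\pi)^{1/2}e^{-k\varrho}$ on $\{\varrho>0\}$. Since $f=O(\varrho^{-1/2})$ and $f_z=O(\varrho^{1/2})$, we conclude that
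\[
f_y=c_0P^{-1/2}\delta_0,\qquad f_x=c_1P^{-1/2}\delta_0+c_2P^{-3/2}\delta_0,\qquad f_z=ic_2P^{-3/2}\delta_0 .
\]
Then $\Div f_\parallel=-c_1P^{1/2}\delta_0+(kc_1-c_2)P^{-1/2}\delta_0$. On $\{\varrho>0\}$ we have $\bar P^sP^{-1}\delta_0=(2k)^se^{-k\varrho}$. So the condition $g_z=0$ there reads $2(1-\nu)c_2=\nu(kc_1-c_2)$. This yields
\[
\sqrt\pi f_y=c_0\varrho^{-1/2}-kc_0\varrho^{1/2}+\dots,\qquad\sqrt\pi f_x=c_1\varrho^{-1/2}-\frac{2-3\nu}{2-\nu}\,kc_1\varrho^{1/2}+\dots
\]
Comparing with \eqref{eq:edge} and \eqref{eq:psi}, we find
\[
ka=0,\qquad\Big(1+\frac{2-3\nu}{2-\nu}\Big)kb=0 .
\]
Hence $a=b=0$, $\psi=0$, and $f=0$. Then $v$ is a tempered solution of the Lam\'e system in $\R^3$ whose spectrum avoids the origin, so $v=0$. Negative frequencies are handled by conjugation.

\emph{Step 3: The zero frequency.} By Step 2, the original field $w$ and the functions $a,b$ are polynomials in $z$. In particular $w$ is regularized. Let $j$ be the degree of $(e(v),\psi)$ in $z$. By (L1), $a^{(j)}$ and $b^{(j)}$ are constant. By (L2) and elliptic estimates,
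\begin{equation}\label{eq:dec}
\|\partial_z^jw\|_{0,s}\le Cs^{\alpha-j}\quad\text{for }s\ge1 .
\end{equation}
The field $\partial_z^jw-a^{(j)}Z_1-b^{(j)}Z_2$ has a $z$-independent strain. This strain is $O(r^{-1/2})$ near $\ell$ by Step 1, and $O(r^{\alpha-1/2})$ at infinity. The decay excludes extension, bending, and torsion, so the displacement is independent of $z$ up to a rigid motion. Since $\alpha<\frac12$, its expansion in homogeneous solutions shows that the field equals $(\sum\kappa_iU_i,\,cx)$.

If $j\ge1$, then \eqref{eq:dec} forces $\kappa_i=c=0$. If $j\ge2$, it also forces $a^{(j)}=b^{(j)}=0$, which contradicts the definition of $j$. So $j\le1$, and after subtracting a tangent field $j=0$. Subtracting another tangent field leaves $(\kappa_1U_1+\kappa_2U_2,\,0)$, and this vanishes by \eqref{eq:edge}.
\end{proof}

\subsection{Improvement of the deviation}\label{sec:imp}

\begin{proof}[Proof of Proposition \ref{prop:imp}]
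Suppose that there are minimizers $(u_n,K_n)$, thresholds $\delta_n\to0$, and intervals $I_n\subset[-2,2]$ with $|I_n|\to0$, $S_n:=S(I_n)\to0$, and $E(I_n)>\eta S_n$. Then $S_n>0$. Rescale so that $I_n=I=[0,1)$ and $p_I\in\ell$. We may assume that the grids converge.

\emph{Step 1: The limit field.} For fixed $J$ we have $E_n(J)\le S_n/\T(I,J)$. So $J$ is good for large $n$, and $p_J'\to0$. Let $M_n$ be the model of $I$; it tends to $0$. By Lemma \ref{lem:comp}, along a subsequence,
\[
E_n(J)/S_n\to\bar E(J),\qquad(M_{n,J}-M_n)/S_n\to Z_J .
\]
Here $\sum_J\T(I,J)\bar E(J)\le1$ and $Z_I=0$, and the $Z_J$ satisfy the first estimate of Lemma \ref{lem:comp} with $\bar E$ in place of $E$.

The shells exhaust $\R^3\setminus\ell$. On compact subsets, $(\psi_n-\psi_{M_n})/S_n$ is bounded in $C^2$ and $e(u_n-U_{M_n})/S_n$ is bounded in $C^1$. There, both $(u_n,\psi_n)$ and the model solve
\begin{equation}\label{eq:EL}
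\Div\sigma(u)=0,\qquad\sigma(u)n_K=0\ \text{ on both faces},\qquad-\Div\frac{\nabla\psi}{\sqrt{1+|\nabla\psi|^2}}=[W(e(u))] .
\end{equation}
We subtract the two systems. Schauder estimates, applied alternately to the last equation and to the traction problem, bound all derivatives of the two quotients. So, after subtracting rigid motions, $(u_n-U_{M_n},\,\psi_n-\psi_{M_n})/S_n$ converges smoothly away from $\ell$ to a pair $w$. By \eqref{eq:face} and $\Div\sigma(U)=0$, the quantities $\sigma(U)$, $\partial_y\sigma(U)e_y$, and $\nabla W(e(U))$ vanish on the faces. Hence the linearization of \eqref{eq:EL} is \eqref{eq:lin}, and $w$ is a linearized field. The rescaled norm of $w-Z_J$ on the limit of $Q_J$ is at most $\bar E(J)$.

\emph{Step 2: Conditions (L1) and (L2).} Let $t\in J$ with $|J|=s\ge1$, and put $D=s+|t|$. Join $I$ to $J$ by going up to intervals of length comparable to $D$, across, and down. Since $\bar E\le1/\T(I,\cdot)$, we get
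\[
\bar E(J)+|Z_J|_J\le CD^\alpha(D/s)^{1+\theta}.
\]
This gives (L2). Next put
\[
N(t)=C(1+|t|)^3+C\sum_{J\ni t,\ |J|\le1}|J|^\theta\bar E(J).
\]
Its integrals grow polynomially. If $N(t)<\infty$, the position of the front of $Z_J$ at height $t$ converges, as $J$ shrinks to $t$, to a point $(a(t),b(t))$. The summation in Lemma \ref{lem:two}(i) then gives (L1).

\emph{Step 3: Condition (L3).} Fix $h$, and let $N_n$ be defined by \eqref{eq:N}. By Fatou's lemma, for a.e.\ $t$ there is a subsequence along which $(N_n(t)+N_n(t+h))/S_n$ is bounded. We apply Lemma \ref{lem:two} to the unit interval containing $t$, with $z_1=t$, $z_2=t+h$, and $\eps$ a fixed multiple of $S_n$. It gives models $\tilde M_n$, and we may assume that $(\tilde M_n-M_n)/S_n\to Z$.

By part (ii) of that lemma, the difference of the two truncated fluxes is $o(S_n)$. Divide it by $S_n$. By part (i), the volume integrand is dominated by $Cd^{-2-\theta}$ and the surface terms by $Cd^{-1-\theta}$. The surface terms include the thin region between the two cracks, whose contribution vanishes in the limit by \eqref{eq:face}. Dominated convergence gives $\LL_{t,h}(w-Z)=0$.

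Part (i) also shows that $\|w-Z\|_{t',s}=O(s^{-\theta})$ as $s\to0$, for $t'=t$ and $t'=t+h$. A nonzero translation field has norm comparable to $s^{-1}$. So (L1) implies that the front of $Z$ interpolates $(a,b)$ at these two heights. Thus $Z-Z^{t,h}$ has only the components $c$ and $\kappa$, and (L3) follows.

\emph{Step 4: Conclusion.} By Proposition \ref{prop:liou}, $w$ is a tangent field $Z_*$, up to a rigid motion. The model $M_n+S_nZ_*$ is admissible for $I$, and its deviation is $o(S_n)$ by Step 1. This contradicts $E_n(I)>\eta S_n$.
\end{proof}

\subsection{The bad mass}\label{sec:bad}

\begin{lemma}[Bad intervals carry excess]\label{lem:bad}
If $\delta$ is small, there is $\eps_3=\eps_3(\delta)>0$ such that the following holds. If $J$ is a maximal bad interval with $|J|\le\eps_3$, and $O$ is a rotation with $|O-\mathrm{Id}|\le\eps_3$, then
\[
\Exc_O\big(u,K;B(p_{\widehat J},|J|/\eps_3)\big)\ge\eps_3|J|^2 .
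\]
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence with $\eps_3\to0$. Rescale so that $p_{\widehat J}=0$ and $|J|=1$. The minimizers $(u_n,K_n)$ subconverge to a topological minimizer $(u,K)$ in $\R^3$, and their excess tends to zero in every ball. We will show that $(u,K)$ is a translate of $(U,H)$.

\emph{Step 1: The limit is planar.} All strict ancestors of $J$ are good. In their shells, $K_n$ is a graph that converges in $C^1$. By Lemma \ref{lem:comp}, the limits of these shells cover $\{z=0,\ r\ge1\}$. The second term of the excess shows that the normal of $K_n$ tends to $\pm e_y$ in measure. So the limit graphs are horizontal. As they overlap, they lie in one plane, which we translate to $\{y=0\}$.

Suppose that $X\in K$ lies outside this plane. Take a small ball $B'$ around $X$ and a very large ancestor. For $\varphi$ in a fixed interval, all lines of direction $O_n\tau$ through $B'$ meet the graph in the shell of that ancestor. By \eqref{eq:over} and \eqref{eq:ahl}, the excess is then bounded below, a contradiction. Thus $K$ is a proper subset of $\{y=0\}$. Its complement is connected, so $(u,K)$ is minimal among all competitors.

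Next, $e(u)e_z=0$ implies $\partial_z^2u=0$. So $e(u)$ is affine in $z$ in both half-spaces, and by \eqref{eq:ahl} it is independent of $z$. The field $\partial_zu=-\nabla u_z$ then has a gradient that is both skew and symmetric, so it is constant. After subtracting a rigid motion, $u$ is independent of $z$ and $u_z=0$.

Let $f=[u]\in H^{1/2}_{\rm loc}(\R;\R^2)$ and $\Sigma=\operatorname{supp}f$. By minimality, $K=\Sigma\times\{0\}\times\R$. The bounds in the shells give $(-\infty,-1]\subset\Sigma\subset(-\infty,1]$ and $|\nabla^2u|\le Cr^{-3/2}$ for $r\ge1$. Hence $f=O(|x|^{1/2})$ and $f'=O(|x|^{-1/2})$ at infinity.

\emph{Step 2: The set $\Sigma$ is a half-line.} The field $u$ differs from the plane elastic field generated by the jump $f$ by an entire solution with decaying strain, that is, by a rigid motion. So the traction on $\{y=0\}$ is $-\frac14|D|f$, as in \eqref{eq:trac}. Adding the field generated by a compactly supported jump $g\in H^{1/2}$ changes the elastic energy per unit length by
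\begin{equation}\label{eq:g}
\tfrac14\big(\|g\|^2+2\langle|D|f,g\rangle\big).
\end{equation}
This field can be cut off in $X'$ with an arbitrarily small error. It can be used in a long cylinder at the bounded cost of the two end discs. Therefore \eqref{eq:g} is nonnegative whenever the change does not increase the length of the support of the jump. In particular $\langle|D|f,g\rangle=0$ if $\operatorname{supp}g\subset\Sigma$.

Let $\tilde f$ be the Poisson extension of $f$ to the upper half-plane. For $r>1$ it vanishes on the positive axis and satisfies a Neumann condition on the negative axis. Hence $\tilde f=A_*\sqrt r\sin\frac\vartheta2+O(r^{-1/2})$ for some $A_*\in\R^2$. Let $\omega\cdot A_*\ge0$ and $s>0$. The negative part of $\omega\cdot\tilde f+s$ has compact support, and its trace is supported in $\Sigma$. Testing with it shows that it vanishes. So $\omega\cdot f\ge0$ for all such $\omega$. This means that $f=f_*A_*$ with a scalar function $f_*\ge0$.

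Suppose that $\R\setminus\Sigma$ has a bounded component. Split $f_*=f_1+f_2$ into the parts to the left and to the right of it. Both are nonzero, and $f_2$ has compact support. Translate $f_2$ slightly to the left. This preserves the length of the support and $\|f_2\|$. It strictly decreases
\[
\langle|D|f_1,f_2\rangle=-\frac1\pi\iint\frac{f_1(x)f_2(\tilde x)}{(\tilde x-x)^2}\,dx\,d\tilde x .
\]
So \eqref{eq:g} is negative, a contradiction. Thus $\Sigma=(-\infty,x_0]$, and separation of variables gives $f=A_*\sqrt{(x_0-x)_+}$.

\emph{Step 3: Conclusion.} The limit is a translate of $(\kappa_1U_1+\kappa_2U_2,H)$. Its flux vanishes by minimality. By \eqref{eq:J}, $(\kappa_1,\kappa_2)$ is $(\pm1,0)$ or $(0,\pm1)$. For small $\delta$, only $(1,0)$ is compatible with the bounds in the large shells. As in Lemma \ref{lem:comp}, the bound in $Q_{\widehat J}$ shows that the front passes within $C\delta$ of $p_{\widehat J}$. Let $p$ be its point at height $z_J$. By Proposition \ref{prop:flat}, $\dev_{p,J}(M^p)\to0$. So $J$ is good for large $n$, a contradiction.
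\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mass}]
Rescale to $|I|=1$. By \eqref{eq:N}, there are points $z_1$ and $z_2$ in the leftmost and rightmost unit intervals of $5I$ with $N(z_i)\le CS(I)$. We apply Lemma \ref{lem:two} with $\eps=C(S(I)+\lambda(M_I))$, which we may assume to be positive, and choose $M$ with $\kappa=0$. Let $O$ be the rotation of $M$, so that $|O-\mathrm{Id}|\le C\eps_2$. By Lemma \ref{lem:two}(iii) and Proposition \ref{prop:cal},
\[
\Exc_O(v,L;\R^3)\le C\eps^2 .
\]
For $J$ as in the statement, let $B_J=B(p_{\widehat J},|J|/\eps_3)$. By Lemma \ref{lem:comp}, its center is within $C(\delta+\eps)$ of the front of $M$. If $\eps_2$ is small compared to $\eps_3$, then $(v,L)=(u-\ra,K)$ in $B_J$, and Lemma \ref{lem:bad} applies.

By Vitali's lemma there is a disjoint subfamily $(B_{J'})$ such that each $B_J$ meets some $B_{J'}$ with $|J'|\ge|J|$. The intervals $J$ assigned to one $J'$ are disjoint and lie in an interval of length $C|J'|/\eps_3$. So their squared lengths add up to at most $C|J'|^2$. By superadditivity,
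\[
\sum_J|J|^2\le C\sum_{J'}|J'|^2\le C\sum_{J'}\Exc_O(v,L;B_{J'})\le C\eps^2 .\qedhere
\]
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:flat}}\label{app}

For $X\in K$ let $\omega(X,s)=s^{-2}\int_{B(X,s)}|e(u)|^2$. Let $\beta(X,s)$ be the bilateral flatness. This is the least $\beta$ for which there is a plane through $X$ such that, within $B(X,s)$, each of $K$ and the plane lies within $\beta s$ of the other. Whenever these quantities appear, we assume that $B(X,2s)\subset\Omega$. The letters $\lambda,\tau$ now denote constants.

\begin{lemma}\label{A1}
There are $\lambda\in(0,10^{-2})$, $\tau>0$, and $\eps'>0$, with $\tau':=\tau/\lambda\le10^{-15}$, such that the following holds for topological minimizers. If $\beta(X,s)\le\tau$ and $\omega(X,s)\le\eps'$, then $\beta(X,\lambda s)\le\tau$.
\end{lemma}

\begin{proof}
Take a sequence with $X=0$, $s=1$, $\beta_n(0,1)\le\tau$, and $\omega_n(0,1)\to0$. The cracks subconverge to a minimal set $\Sigma$, which is rectifiable and stationary \cite{Alm}. Compare it with a disc together with a thin spherical strip. This shows that its density ratios in balls of radius $\frac14$ centered in $\Sigma\cap B(0,\frac23)$ are at most $1+C\tau$. For small $\tau$, Allard's theorem \cite{All} shows that $\Sigma\cap B(0,\frac12)$ is a smooth minimal graph with $C^2$ norm at most $C\tau$. Hence $\limsup\beta_n(Y_n,\lambda)\le C\lambda\tau$ for all $Y_n\in K_n\cap B(0,\frac13)$. We choose $\lambda$ with $C\lambda\le\frac12$, and then $\tau$.
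\end{proof}

\begin{lemma}\label{A2}
Let $Y\in K$ with $\beta(Y,100h)\le\tau'$, and let $n$ be the normal of a corresponding plane. Let $\ra^\pm$ be the $L^2$ projection of $u$ onto the rigid motions in $B^\pm=B(Y\pm8hn,h)$. Let $G$ be the set of points $X\in B(Y,4h)\setminus K$ that have a nearest point $X^*\in K$ with $\beta(X^*,s)\le\tau'$ for $|X-X^*|\le s\le100h$. Then $G=G^+\cup G^-$, where the points of $G^\pm$ are joined to $B^\pm$ in $B(Y,100h)\setminus K$, and
\[
\int_{G^\pm}|u-\ra^\pm|^2\le Ch^2\int_{B(Y,100h)}|e(u)|^2 .
\]
\end{lemma}

\begin{proof}
Let $X\in G$ and $s=|X-X^*|$. Let $n_j$ be the normal of an approximating plane in $B(X^*,2^{j+2}s)$. Orient $n_0$ towards $X$ and the others consistently. Join $X$ to the points $X^*+2^jsn_j$ in turn until $2^js\ge8h$, and then to the center of $B^+$ or $B^-$. Along this polygon, the distance to $K$ is at least a fixed multiple of $s$ plus the arclength from $X$.

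Thicken each polygon by balls whose radius is a small multiple of this quantity. The union of $B^\pm$ and the thickened polygons that end there is a John domain with a universal constant. Korn's and Poincar\'e's inequalities in John domains \cite{DRS} give the estimate.
\end{proof}

The next lemma is a variant of the energy decay in \cite{LL1}, which we need for topological minimizers.

\begin{lemma}\label{A3}
There are $l\in\mathbb N$ and $\eps''\in(0,\lambda^{2l}\eps']$ such that the following holds for topological minimizers. Suppose that $\beta(X,s)\le\tau$, that $\omega(X,s)\le\eps''$, and that $K$ separates the two poles of $B(X,s)$. Then $\omega(X,\lambda^ls)\le\frac12\omega(X,s)$.
\end{lemma}

\begin{proof}
Take a sequence as in Lemma \ref{A1}, with separating cracks and with $\omega_n=\omega_n(0,1)>0$. Let $\Omega_n^\pm$ be the components of $B(0,1)\setminus K_n$ that contain the poles. After subtracting rigid motions, $u_n/\sqrt{\omega_n}$ converges smoothly on each side of $\Sigma$ to a function $w$. Testing with smooth functions multiplied by $1_{\Omega_n^\pm}$ shows that $w$ solves the traction-free problem. Hence $\int_{B(0,s)}|e(w)|^2\le Cs^3$ for $s\le\frac15$. Let $\mu$ be the weak limit of $\omega_n^{-1}|e(u_n)|^2\,dX$. It suffices to show that $\mu(\Sigma\cap B(0,\frac15))=0$, and to choose $l$ with $C\lambda^l\le\frac14$.

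Fix $R\in(\frac15,\frac14)$ with $\mu(\partial B(0,R))=0$. Let $h$ be small and $n$ large. Let $d_\Sigma$ be the signed distance to $\Sigma$, and put
\[
A_h=\overline{B(0,\tfrac13)}\cap\big(\{h/2\le|d_\Sigma|\le200h\}\cup\{||X|-R|\le200h\}\big).
\]
For $Y\in K_n$ with $||Y|-R|\le4h$, let $s(Y)$ be the largest $s\le\lambda$ with $\omega_n(Y,s)\ge\eps'$, or zero if there is none. These radii tend to zero uniformly. By Lemma \ref{A1} and its proof, $\beta_n(Y,s)\le\tau'$ for $s(Y)\le s\le\lambda$. Vitali's lemma gives balls $B_j$ that cover all the balls $B(Y,s(Y))$ and satisfy
\[
\sum_j\HH^2(\partial B_j)\le C\int_{A_h}|e(u_n)|^2 .
\]

Let $(Y_i)$ be a maximal $h$-separated subset of $K_n\cap B(0,R+5h)$. Let $(\phi_i)$ be a partition of unity subordinate to the balls $B(Y_i,4h)$, with $|\nabla\phi_i|\le C/h$. Put $v^\pm=\sum\phi_i\ra_i^\pm$, with $\ra_i^\pm$ from Lemma \ref{A2}. Let $\zeta$ be a cut-off function that equals one on $\{|d_\Sigma|\le h\}\cap B(0,R)$, vanishes outside $\{|d_\Sigma|<2h\}\cap B(0,R+h)$, and has $|\nabla\zeta|\le C/h$. Define $v=u_n+\zeta(v^\pm-u_n)$, with the sign $+$ in $\Omega_n^+$ and the sign $-$ elsewhere. Then reset $v=0$ in $\bigcup B_j$, and add $\bigcup\partial B_j$ to the crack. The new crack is closed and contains $K_n$, so this is a topological competitor.

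Korn's inequality in the sets $B(Y_i,20h)\cap\{\pm d_\Sigma>h/2\}$ bounds the integral of $|e(v^\pm)|^2$ by $C\int_{A_h}|e(u_n)|^2$. It gives the same bound for $h^{-2}|v^\pm-u_n|^2$ on $\{h<\pm d_\Sigma<2h\}$. On the rest of the support of $\nabla\zeta$, outside the balls $B_j$, Lemma \ref{A2} gives this bound too; the signs agree because $K_n$ separates. Minimality now yields
\[
\int_{\{\zeta=1\}}|e(u_n)|^2\le C\int_{A_h}|e(u_n)|^2 .
\]
Hence $\mu(\Sigma\cap B(0,R))\le C\mu(A_h)$, and the right-hand side tends to zero with $h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
\emph{Step 1: Flatness at all scales.} If $\beta(X,s)\le\tau'$ with normal $n$, let $\ra^\pm$ be the projections of $u$ onto the rigid motions in $B(X\pm\frac s2n,\frac s4)$. Define the normalized jump $\mathcal J(X,s)=s^{-1/2}|\ra^+(X)-\ra^-(X)|$. We claim that, for a large constant $\mathcal J_0$, the conditions
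\begin{equation}\label{eq:it}
\beta(X,s)\le\tau,\qquad\omega(X,s)\le\eps'',\qquad\mathcal J(X,s)\ge\mathcal J_0
\end{equation}
pass from $s$ to $\lambda^ls$.

For $\beta$ this follows from Lemma \ref{A1}. For $\mathcal J$, Korn's inequality along two chains of balls gives $\mathcal J(X,\lambda^ls)\ge\lambda^{-l/2}(\mathcal J(X,s)-C)$. For $\omega$, consider a sequence that satisfies the first two conditions in $B(0,1)$ and has $\mathcal J(0,1)\to\infty$. The limit crack separates the poles, since otherwise a chain of balls joining them would bound $\mathcal J$. By Lemma \ref{A3}, the limit has $\omega(0,\lambda^l)\le\eps''/2$. The convergence of the elastic energies proves the claim.

Now let $X_0\in\Omega\cap H\setminus\ell$. The field $U$ is smooth up to both faces near $X_0$, and $[U](X_0)\ne0$. Since $\Omega\setminus H$ is connected, the same rigid motion is subtracted from $u_n$ on both sides. So there is $s_0>0$ such that, for large $n$, \eqref{eq:it} holds with $s=s_0$ at all $X\in K_n\cap B(X_0,s_0)$. Thus $\beta_n\le\tau'$ at all these points and all smaller scales. By Reifenberg's theorem \cite{DPT}, near $X_0$ the set $K_n$ is the common boundary of two domains $\Omega_n^\pm$ that fill its complement. Lemma \ref{A3} now applies at all small scales. It gives $\omega_n(X,s)\le Cs^p$, with $p\in(0,1)$ and $C$ independent of $n$.

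\emph{Step 2: Smoothness.} Let $Y\in K_n$ be near $X_0$, and let $h$ be small. Lemma \ref{A2} applies with $G=B(Y,4h)\setminus K_n$. So we can interpolate between $u_n$ and $\ra^\pm$ in $\Omega_n^\pm\cap B(Y,4h)\setminus B(Y,2h)$, at a cost of at most $Ch^{2+p}$. Inside $B(Y,2h)$ we may then use $\ra^+$ on any set of finite perimeter that differs from $\Omega_n^+$ only in $B(Y,h)$, and $\ra^-$ on its complement.

This shows that the sets $\Omega_n^+$ are almost minimizers of the perimeter, with error $Ch^{2+p}$. They converge to a half-space. By \cite{Tam}, near $X_0$ their boundaries are graphs with uniformly bounded $C^{1,p/2}$ norm. Schauder estimates for the traction problem give uniform $C^{0,p/2}$ bounds for $e(u_n)$ up to both faces. Hence \eqref{eq:EL} holds weakly, and the usual bootstrap bounds all derivatives of $\psi_n$ and $e(u_n)$. Together with interior estimates away from $H$, this proves the proposition.
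\end{proof}

\end{document}
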